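\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\bL}{\mathsf{L}}
\newcommand{\bR}{\mathsf{R}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\bt}{\mathsf{t}}
\newcommand{\bp}{\mathsf{p}}
\newcommand{\bc}{\mathsf{c}}
\newcommand{\be}{\mathsf{e}}
\newcommand{\dP}{\mathbf{P}}
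\newcommand{\Linv}{\mathsf{L}_{\mathrm{wt}_0}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\inva}{\mathrm{inv}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Homp}{\mathcal{H}om_p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}

\begin{document}
\baselineskip=16pt
\parskip=5pt

\title[Virasoro constraints and the Atiyah class]{Virasoro constraints for moduli of sheaves and the Atiyah class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bojko, Lim and Moreira proved the Virasoro constraints for semistable torsion-free sheaves on curves, and on surfaces with $h^{1,0}=h^{2,0}=0$, by wall-crossing down to rank one. We give a direct proof. Powers of the Atiyah class define vector fields on the shifted tangent bundle of a moduli space, and the constraints follow on integrating by parts. No wall-crossing formula and no known case of the constraints is used. The argument allows strictly semistable sheaves, removes the hypothesis $h^{1,0}=0$, and makes the result for one-dimensional sheaves unconditional.
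\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Virasoro constraints are universal linear relations among integrals of tautological classes over moduli spaces of sheaves. Their general form is due to Bojko, Lim and Moreira \cite{BLM}. The purpose of this paper is to give a short proof of the main theorem of \cite{BLM}, in the following stronger form.

\begin{thm}[=Theorem \ref{thm: final}]\label{thm: A}
The Virasoro constraints hold for the following moduli spaces, whether or not there are strictly semistable sheaves:
\begin{enumerate}
\item semistable bundles on a smooth projective curve;
\item slope or Gieseker semistable torsion-free sheaves on a smooth projective surface with $h^{2,0}=0$;
\item semistable one-dimensional sheaves on such a surface.
\end{enumerate}
\end{thm}

As in \cite{BLM}, the statement concerns Joyce's class $[M]^\inva$, which is the virtual class when every semistable sheaf is stable. In \cite[Theorem A]{BLM} the surface must also satisfy $h^{1,0}=0$, and case (3) is conditional on a wall-crossing formula.

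Joyce's class is defined in terms of moduli spaces of pairs, and the core of the paper is a computation on those spaces. It works on any variety.

\begin{thm}[=Theorem \ref{thm: pairs}]\label{thm: B}
The pair Virasoro constraints hold for every moduli space of pairs as in Section \ref{sec: moduli}.
\end{thm}

\begin{thm}[=Theorem \ref{thm: stable}]\label{thm: C}
The Virasoro constraints hold for every moduli space of stable sheaves as in Section \ref{sec: moduli}.
\end{thm}

These two statements are the general conjectures for pairs and for sheaves in \cite[Section 1.3]{BLM}.

\subsection{History}\hfill

\noindent\textbf{Virasoro constraints.}
The constraints reached sheaf theory from Gromov--Witten theory, through the work of Moreira, Oblomkov, Okounkov and Pandharipande on toric threefolds \cite{MOOP}. From that work Moreira \cite{Mo} deduced them for Hilbert schemes of points on surfaces with $H^1=0$, by a universality argument. Van Bree \cite{vB} conjectured them in higher rank.

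The proof in \cite{BLM} constructs a conformal element in Joyce's vertex algebra and uses it to show that wall-crossing preserves the constraints. It then applies the wall-crossing theorems of \cite{Jo} to Bradlow pairs, reducing to symmetric powers of curves and to Hilbert schemes. Bojko \cite{Bo} and Lim--Moreira \cite{LM} later removed the dependence on Gromov--Witten theory. They treat quivers by wall-crossing and pass to $\BP^2$ and $\BP^1\times\BP^1$ by exceptional collections. The paper \cite{LM} also covers moduli of stable one-dimensional sheaves on these two surfaces and on the blow-up of $\BP^2$ at a point. For a general surface, this route still needs the universality argument and the rank reduction. Rasul \cite{Ra} has recently treated Quot schemes on curves, again by wall-crossing.

\noindent\textbf{Atiyah classes and changes of variables.}
In a matrix model, Virasoro constraints come from the substitution $\Phi\mapsto\Phi+\varepsilon\Phi^{k+1}$ in the integral; see for instance \cite{MM}. We make the same substitution, with the Atiyah class as the matrix. The integration by parts that we need is modelled on Markarian's description of the Todd class of a smooth variety as an invariant volume form \cite{Mar}. Kondyrev and Prikhodko \cite{KP} developed this idea using loop spaces, and they trace it to Feigin. Lemma \ref{lem: cardy} is a version in families of the Cardy condition \cite{CW}.

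Two formal steps have counterparts in \cite{BLM}, and we prove both here. Lemma \ref{lem: euler} is their projective bundle compatibility, with essentially their computation. Lemma \ref{lem: bracket} is the transpose of Borcherds' observation \cite{Bor} that primary states are closed under the bracket; its relevance to this problem was discovered in \cite{BLM}.

\subsection{Moduli of sheaves and pairs}\label{sec: moduli}
Let $X$ be a smooth connected projective variety of dimension $m$. All moduli spaces have fixed topological type.

By a \emph{moduli space of stable sheaves} we mean a projective moduli scheme $M$ of semistable sheaves $F$ on $X$, all of which are stable and satisfy $\Ext^{>2}(F,F)=0$.

Fix a coherent sheaf $V$ on $X$. By a \emph{moduli space of pairs} we mean a projective scheme $P$ which is an open substack of the stack of all morphisms $V\to F$ to coherent sheaves, and whose points satisfy $\Ext^{>1}([V\to F],F)=0$. Here $V$ is placed in degree $0$.

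The virtual classes $[M]^\vir$ and $[P]^\vir$ come from the usual obstruction theories. The tangent and obstruction spaces are $\Ext^{1}(F,F)$ and $\Ext^{2}(F,F)$ for $M$, and $\Ext^{0}([V\to F],F)$ and $\Ext^{1}([V\to F],F)$ for $P$. Determinants are not fixed, and we do not consider reduced virtual classes.

\subsection{Outline of the proof}
Suppose first that $P$ is unobstructed of dimension $d$. Regard its Hodge cohomology as the algebra of functions on the total space of $\CA=T_P[-1]$. If $\pi\colon F\to Q$ is the cone of the universal pair, then $\CA$ consists of the maps $a\colon Q\to F$, and the Atiyah class of $F$ along $P$ is the linear function $\Phi=a\pi$. Descendents are traces of powers of $\Phi$. Consider the vector field
\[v_k=(a\pi)^k a .\]
It sends $\Phi$ to $\Phi^{k+1}$, so it acts on descendents as the derivation part of the Virasoro operator $\bL_k^V$. By Riemann--Roch, its divergence is the remaining part. Hence
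\[\bL^V_k(D)=\dv(D\,v_k).\]
If the left side is a $d$-form, then $D\,v_k$ has coefficients in $\Omega_P^{d+1}=0$. So the left side vanishes, and this is the constraint.

Section \ref{sec: parts} shows that divergences also integrate to zero against virtual classes, and Section \ref{sec: pairs} carries out the computation above. Section \ref{sec: sheaves} passes from pairs to sheaves using only the definition of $[M]^\inva$. The external inputs are foundational: derived moduli stacks and their tangent complexes, and the facts about Hochschild homology and Riemann--Roch listed in Section \ref{sec: facts}. For curves the relevant spaces of pairs are unobstructed, and Sections \ref{sec: facts} and \ref{sec: divproof} can be skipped.

\subsection{Notation and conventions}
We work over $\BC$, with complex coefficients in homology and cohomology. All functors are derived. The projections of $B\times X$ to $B$ and $X$ are $p$ and $q$, and $\Homp=p_*\mathcal{H}om$. Traces of endomorphisms of perfect complexes are categorical traces, so they include the usual signs.

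\section{Virasoro constraints}

This section recalls the definitions from \cite{BLM} and \cite{Jo} that enter the statements.

\subsection{Descendents}
Let $\BD$ be the free supercommutative algebra on symbols $\ch_i(\gamma)$, for $i\geq0$, which are linear in $\gamma\in H^\bullet(X)$. For $\gamma\in H^{r,s}(X)$ the symbol has degree $2i-r+s$. (It is written $\ch_i^{\mathrm H}(\gamma)$ in \cite{BLM}. The completion taken there plays no role, since an integral sees only one degree.) A perfect complex $F$ on $B\times X$ defines a homomorphism
\begin{equation}\label{eq: xi}
\xi_F\colon\BD\to H^\bullet(B),\qquad \xi_F(\ch_i(\gamma))=p_*\big(\ch_{i+m-r}(F)\,q^*\gamma\big).
\end{equation}
Write $\Delta_*\td(X)=\sum_t\gamma^L_t\otimes\gamma^R_t$ with $\gamma_t^L\in H^{r_t,s_t}(X)$, and put
\[\bt_{ij}=i!\,j!\sum_t(-1)^{m-r_t}\ch_i(\gamma^L_t)\otimes\ch_j(\gamma^R_t)\in\BD\otimes\BD .\]
Let $G$ and $F$ be perfect on $B_1\times X$ and $B_2\times X$. By Grothendieck--Riemann--Roch, the complex $\Homp(G,F)$ on $B_1\times B_2$ has Chern character
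\[\sum_tp_*\big(\ch(G^\vee)\,q^*\gamma_t^L\big)\otimes p_*\big(\ch(F)\,q^*\gamma_t^R\big).\]
Therefore
\begin{equation}\label{eq: grr}
\ch_n\Homp(G,F)=\sum_{i+j=n}\frac{(-1)^i}{i!\,j!}\,(\xi_G\otimes\xi_F)(\bt_{ij}),
\end{equation}
provided the pushforward in \eqref{eq: xi} vanishes for $i<0$. This is so if the bases are smooth and projective, because it has Hodge type $(i,i-r+s)$. It is so for any base if $X$ is a curve or a surface with $h^{2,0}=0$, because then $|r-s|\leq1$ and its degree is negative.

\subsection{Virasoro operators}
For $k\geq-1$ let $\bR_k$ be the even derivation of $\BD$ with
\[\bR_k\big(i!\,\ch_i(\gamma)\big)=i\cdot(i+k)!\,\ch_{i+k}(\gamma),\]
where the right side is zero for $i=0$. Let $\bT_k\in\BD$ be the image of $\sum_{i+j=k}\bt_{ij}$ under multiplication. For $k\geq0$ let $\bp_k=k!\,\ch_k\big(\ch(V^\vee)\td(X)\big)$. The Virasoro operators are
\[\bL_k=\bR_k+\bT_k,\qquad \bL_k^V=\bL_k-\bp_k,\qquad
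\Linv=\sum_{j\geq-1}\frac{(-1)^j}{(j+1)!}\,\bL_j\bR_{-1}^{j+1}.\]
Tensoring $F$ with a line bundle on $B$ of first Chern class $\zeta$ replaces $\xi_F$ by $\xi_F\circ e^{\zeta\bR_{-1}}$. Since $\bR_{-1}\Linv=0$, the element $\Linv(D)$ defines a class on a moduli space $M$ of stable sheaves. Its pullback to the base of a family $F$ is $\xi_F(\Linv D)$.

The constraints for $M$, and for a moduli space $P$ with universal pair $q^*V\to F$, are
\begin{align}
\int_{[M]^\vir}\Linv(D)&=0&&(D\in\BD),\label{eq: virM}\\
\int_{[P]^\vir}\xi_F(\bL^V_kD)&=0&&(D\in\BD,\ k\geq0).\label{eq: virP}
\end{align}

\subsection{Invariant classes and primary states}\label{sec: inv}
Let $\CM$ be the stack of perfect complexes on $X$, and let $\CM_\alpha$ be its part of topological type $\alpha$. For $u\in H_\bullet(\CM)$ write $\langle u,D\rangle$ for the pairing of $u$ with the realization of $D$ by the universal complex.

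\begin{definition}\label{def: primary}
A class $u\in H_\bullet(\CM)$ of even degree is \emph{primary} if
\[\langle u,\bL_kD\rangle=\delta_{k,0}\langle u,D\rangle\qquad\text{for all }k\geq0,\ D\in\BD .\]
\end{definition}

A primary class annihilates $\Linv(D)$: the terms with $j\geq1$ vanish, and those with $j=-1$ and $j=0$ cancel.

For the rest of this subsection, $X$ is a curve or a surface with $h^{2,0}=0$. The action of $B\mathbb G_m$ on $\CM$ gives a translation operator $T$ on homology, and the formula for twisting shows that $\langle Tu,D\rangle=\langle u,\bR_{-1}D\rangle$. Let $\Sigma\colon\CM\times\CM\to\CM$ be the direct sum map. Let $F_1,F_2$ be the two universal complexes, and put
\[\Theta=\Homp(F_1,F_2)^\vee\oplus\Homp(F_2,F_1).\]
Joyce's Lie bracket on $H_\bullet(\CM)/\operatorname{im}T$ is induced by the product
\begin{equation}\label{eq: product}
u_{(0)}u'=(-1)^{\chi(\alpha,\beta)}\Res_z\,\Sigma_*(e^{zT}\otimes1)\Big(\sum_{n\geq0}z^{\rho-n}c_n(\Theta)\cap(u\boxtimes u')\Big).
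\end{equation}
Here $u\in H_\bullet(\CM_\alpha)$ and $u'\in H_\bullet(\CM_\beta)$ are even, $\rho$ is the rank of $\Theta$ on $\CM_\alpha\times\CM_\beta$, and $\Res_z$ is the coefficient of $z^{-1}$.

Let $M_\alpha$ be one of the spaces in Theorem \ref{thm: A}. Write $\tau$ for the slope or the reduced Hilbert polynomial, as appropriate, and $r(\alpha)>0$ for the multiplicity. Choose $N$ such that $F(N)$ is globally generated and has no higher cohomology for all semistable $F$ of type $\alpha$. Put $V=\CO_X(-N)$ and $\chi_\alpha=\chi(\alpha(N))>0$.

Let $P_\alpha$ parametrize the non-zero maps $V\to F$, with $F$ semistable of type $\alpha$, which factor through no subsheaf $G$ with $0<r(G)<r(F)$ and $\tau(G)=\tau(F)$. These are the stable pairs for a small stability parameter, and they form a fine projective moduli space \cite{Li}. The choice of $N$ gives
\[\Ext^i([V\to F],F)=\Ext^{i+1}(F,F)\qquad(i\geq1),\]
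so $P_\alpha$ is a moduli space of pairs in our sense. On $P_\alpha$ the bundle $\Homp(q^*V,F)$ has a nowhere vanishing section. Let $E$ be the quotient bundle, of rank $\chi_\alpha-1$, and let
\begin{equation}\label{eq: u}
u_\alpha\in H_\bullet(\CM_\alpha)\quad\text{be the pushforward of}\quad c_{\mathrm{top}}(E)\cap[P_\alpha]^\vir
\end{equation}
along the map classifying $F$.

The classes $[M_\alpha]^\inva\in H_\bullet(\CM_\alpha)/\operatorname{im}T$ are defined recursively by
\begin{equation}\label{eq: recursion}
u_\alpha\equiv\sum\frac{(-1)^{l+1}\chi_{\alpha_1}}{l!}
\big[\big[\cdots\big[[M_{\alpha_1}]^\inva,[M_{\alpha_2}]^\inva\big],\dots\big],[M_{\alpha_l}]^\inva\big]
\end{equation}
modulo $\operatorname{im}T$; see \cite[Theorem 5.7]{Jo} and \cite[Section 5.3]{BLM}. The sum runs over the finitely many decompositions $\alpha=\alpha_1+\dots+\alpha_l$ with $\tau(\alpha_i)=\tau(\alpha)$ and $M_{\alpha_i}\neq\emptyset$. The same $N$ serves for each $\alpha_i$, as one sees by taking direct sums. Our proof applies to every such $N$, so we do not need to know that the result is independent of it.

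\begin{definition}\label{def: virinv}
The space $M_\alpha$ \emph{satisfies the Virasoro constraints} if $[M_\alpha]^\inva$ has a primary representative in $H_\bullet(\CM_\alpha)$.
\end{definition}

\begin{remark}
In \cite{BLM} this condition is written $[M_\alpha]^\inva\in\check P_0$. There $\check P_0$ consists of the classes with a representative $u$ such that $L_ku=\delta_{k,0}u$ for $k\geq0$, where $L_k$ is the transpose of $\bL_k$. A separate result, \cite[Theorem B]{BLM}, identifies these transposes with the modes of a conformal element. That identification accounts for the terminology, and no proof below uses it.
\end{remark}

\section{Integration by parts}\label{sec: parts}

\subsection{Vector fields and divergence}
Let $Y$ be a quasi-smooth derived scheme whose truncation $Y_0$ is projective. Put
\[\CA=\BT_Y[-1],\qquad \CS=\CS_Y=\bigoplus_{n\geq0}\CS^n,\qquad\CS^n=\Sym^n(\CA^\vee)=\Sym^n(\BL_Y[1]).\]
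The algebra $H^\bullet(Y,\CS)$ is supercommutative and contravariant in $Y$. For a smooth projective variety $Z$ we have $H^e(Z,\CS^n_Z)=H^{n+e}(Z,\Omega_Z^n)$, which identifies $H^\bullet(Z,\CS_Z)$ with $H^\bullet(Z)$. We rescale this identification by the $n$th power of a universal constant, so that the Chern character of a perfect complex is the trace of the exponential of its Atiyah class.

Let $\partial\colon\CS\to\CS\otimes\CA^\vee$ be the $\CO_Y$-linear derivation which is the identity on $\CA^\vee$. A \emph{vector field} is an element
\[v\in H^0(Y,\CS\otimes\CA)=\Hom(\CA^\vee,\CS).\]
It extends to an $\CO_Y$-linear derivation of $\CS$, namely the contraction of $\partial$ with $v$, which we also call $v$. Its \emph{Jacobian} $\partial v\in H^0(Y,\CS\otimes\CA^\vee\otimes\CA)$ is an endomorphism of $\CA$ with coefficients in $\CS$. Its \emph{divergence} is
\[\dv v=\tr(\partial v)\in H^0(Y,\CS).\]
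The Leibniz rule for $\partial$ gives
\begin{equation}\label{eq: leibniz}
\dv(xv)=v(x)+x\dv v\qquad\text{for }x\in H^0(Y,\CS).
\end{equation}

Suppose that $Y$ has virtual dimension $d\geq0$. By resolution of singularities we may write
\begin{equation}\label{eq: cycle}
[Y_0]^\vir=\sum_\nu n_\nu\,f_{\nu*}[Z_\nu]\in A_d(Y_0),
\end{equation}
with maps $f_\nu\colon Z_\nu\to Y_0$ from smooth connected projective varieties of dimension $d$.

\begin{theorem}\label{thm: div}
For every $w\in H^0(Y,\CS^{d+1}\otimes\CA)$,
\[\sum_\nu n_\nu\int_{Z_\nu}f_\nu^*(\dv w)=0 .\]
\end{theorem}

If $Y$ is smooth there is nothing to prove, since $\CS^{d+1}=0$. In general, we recognize the integral as the leading term of a trace on Hochschild homology.

\subsection{Hochschild homology}\label{sec: facts}
Let $\Delta\colon Y\to Y\times Y$ be the diagonal and let $\CO_\Delta=\Delta_*\CO_Y$. We use the following standard results.

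\begin{enumerate}
\item[(a)] \emph{Hochschild--Kostant--Rosenberg} \cite{BN,TVe}. There is an equivalence of commutative $\CO_Y$-algebras $\Delta^*\CO_\Delta\simeq\CS$, functorial in $Y$.

\item[(b)] \emph{Traces} \cite{BFN,HSS,KP}. Continuous endofunctors of $\QCoh(Y)$ correspond to kernels $K$ on $Y\times Y$, and the trace $\Tr$ of such a functor is $\Gamma(Y,\Delta^*K)$. In particular $\HH_0(\Perf Y)=H^0(Y,\Delta^*\CO_\Delta)$. An exact $\BC$-linear functor $\phi\colon\Perf Y\to\Perf Y'$ extends to $\QCoh$, where it has a continuous right adjoint $\phi^R$. It acts on Hochschild homology by
\[\Tr(\id)\xrightarrow{\ \mathrm{unit}\ }\Tr(\phi^R\phi)\simeq\Tr(\phi\phi^R)\xrightarrow{\ \mathrm{counit}\ }\Tr(\id).\]
A pullback functor acts by the natural pullback on $H^0(Y,\Delta^*\CO_\Delta)$.

\item[(c)] \emph{Additivity} \cite{Ke,HSS}. The map $\HH_0(\phi)$ is additive in cofibre sequences of exact functors.

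\item[(d)] \emph{Riemann--Roch}. The Baum--Fulton--MacPherson map $G_0(Y_0)_\BQ\to A_\bullet(Y_0)_\BQ$ is an isomorphism. For $f\colon Z\to Y_0$ with $Z$ smooth and projective, it sends $[f_*\CO_Z]$ to $f_*(\td(Z)\cap[Z])$ \cite[Section 18.3]{Fu}. It sends $[\CO_Y]=\sum_i(-1)^i[\pi_i\CO_Y]$ to $\td(\BT_Y)\cap[Y_0]^\vir$; see \cite[Section 4]{CK} for dg-manifolds and \cite[Section 6]{Kh} for derived schemes.
\end{enumerate}

The sheaf $\CO_Y$ has bounded coherent cohomology and $Y_0$ is proper, so $\Gamma(Y,-)$ preserves perfect complexes. By (a) and (b) it induces a linear map
\[\epsilon_Y\colon H^0(Y,\CS)=\HH_0(\Perf Y)\longrightarrow\BC .\]

\subsection{Proof of Theorem \ref{thm: div}}\label{sec: divproof}

\begin{lemma}\label{lem: leading}
Let $x\in H^0(Y,\CS^n)$. If $n>d$ then $\epsilon_Y(x)=0$. If $n=d$ then
\[\epsilon_Y(x)=\kappa_d\sum_\nu n_\nu\int_{Z_\nu}f_\nu^*x,\]
where $\kappa_d\neq0$ depends only on $d$.
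\end{lemma}

\begin{proof}
For a bounded coherent complex $G$ on $Y$, the functor $\Gamma(Y,G\otimes-)$ induces a linear form on $H^0(Y,\CS)$. By (c), this form depends only on $[G]\in G_0(Y_0)_\BQ$, and does so linearly. For $G=f_*\CO_Z$ it is $\epsilon_Z\circ f^*$, by the projection formula.

By (d), the image of $[\CO_Y]-\sum n_\nu[f_{\nu*}\CO_{Z_\nu}]$ in the Chow group has dimension less than $d$. By descending induction on dimension, this difference is a rational combination of classes $[f_*\CO_Z]$ with $Z$ smooth and projective of dimension less than $d$. Since $\CS^n_Z=0$ for $n>\dim Z$, we obtain
\[\epsilon_Y(x)=\sum_\nu n_\nu\,\epsilon_{Z_\nu}(f_\nu^*x)\qquad(n\geq d),\]
and this vanishes for $n>d$.

It remains to compute $\epsilon_Z$ on the line $H^{d,d}(Z)$, for $Z$ smooth connected and projective of dimension $d$. Define $\kappa_d$ by $\epsilon_{\BP^d}=\kappa_d\int_{\BP^d}$ on $H^{d,d}(\BP^d)$. Choose a finite map $g\colon Z\to\BP^d$. Modulo classes of proper linear subspaces we have $[g_*\CO_Z]=\deg(g)[\CO_{\BP^d}]$. As above, it follows that $\epsilon_Z\circ g^*=\deg(g)\,\epsilon_{\BP^d}$ on $H^{d,d}(\BP^d)$. Hence $\epsilon_Z=\kappa_d\int_Z$ on $H^{d,d}(Z)$.

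Finally, the Hochschild class of a point sheaf on $\BP^d$ restricts to zero on a hyperplane missing the point, so it lies in $H^{d,d}(\BP^d)$. Its image under $\epsilon_{\BP^d}$ is $1$. Thus $\kappa_d\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: div}]
The diagonal is a section of $\pr_1$, so $\BL_\Delta\simeq\BL_Y[1]=\CA^\vee$. The universal derivation of the $\CO_{Y\times Y}$-algebra $\CO_\Delta$ is therefore a morphism
\[\mathrm d\colon\CO_\Delta\longrightarrow\Delta_*\BL_\Delta\simeq\CO_\Delta\otimes\pr_1^*\CA^\vee\]
in $\QCoh(Y\times Y)$. Let $\ell\colon\CO_\Delta\otimes\pr_1^*\CA\to\CO_\Delta$ be its transpose. By (a), its pullback to the diagonal is a map $\Delta^*\ell\colon\CS\otimes\CA\to\CS$.

\emph{The form $\epsilon_Y$ vanishes on the image of $\Delta^*\ell$.}
The map $\pr_{1*}\mathrm d\colon\CO_Y\to\CA^\vee$ is the section $\mathrm d(1)=0$. Hence $\pr_{1*}\ell=0$ by the projection formula. Let $\omega=\Gamma^R(\BC)$. The kernel of $\Gamma^R\Gamma$ is $\CO_Y\boxtimes\omega$, so the unit is a morphism $\eta\colon\CO_\Delta\to\CO_Y\boxtimes\omega$. By (b), $\epsilon_Y$ factors through $H^0(\Delta^*\eta)$. The adjunction between $\pr_{1*}=\id\otimes\Gamma$ and $\id\otimes\Gamma^R$ gives
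\[\Hom(K,\CO_Y\boxtimes\omega)=\Hom(\pr_{1*}K,\CO_Y),\]
naturally in $K$. So $\eta\circ\ell=0$, and therefore $\epsilon_Y\big((\Delta^*\ell)(w)\big)=0$.

\emph{The lowest term of $\Delta^*\ell$ is the divergence.}
Universal derivations commute with base change, so $\Delta^*\mathrm d$ is a universal $\CO_Y$-linear derivation of $\CS$. So is $\partial$, because $\CS$ is free on $\CA^\vee$. Thus $\Delta^*\mathrm d=J\circ\partial$ for an $\CS$-linear automorphism $J$ of $\CS\otimes\CA^\vee$. Its reduction $J_0$ along $\CS\to\CO_Y$ is an automorphism of $\CA^\vee$. The previous paragraph applies to any identification $\BL_\Delta\simeq\CA^\vee$, so after composing ours with $J_0^{-1}$ we may assume that $J_0=1$. Then $J-1$ strictly raises the symmetric degree, and
\[(\Delta^*\ell)(w)=\dv w+y\qquad\text{with }y\in\bigoplus_{n>d}H^0(Y,\CS^n).\]
Apply $\epsilon_Y$ and use Lemma \ref{lem: leading}.
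\end{proof}

\section{Virasoro constraints for pairs}\label{sec: pairs}

In this section $X$ is arbitrary and $P$ is a moduli space of pairs. The letter $Z$ always denotes a smooth projective variety.

\begin{theorem}\label{thm: pairs}
The constraints \eqref{eq: virP} hold for $P$.
\end{theorem}

\subsection{The vector fields}
Let $\mathfrak M$ be the derived stack of perfect complexes on $X$ \cite{TVa}. Its complex of infinitesimal automorphisms is $\BT_{\mathfrak M}[-1]=\Homp(F,F)$. The tangent map of the morphism $Z\to\mathfrak M$ classifying a complex on $Z\times X$ is the component along $Z$ of the Atiyah class of that complex \cite[Appendix A]{STV}.

The derived stack of pairs is the total space of the perfect complex $\Homp(q^*V,F)$ over $\mathfrak M$. Let $\dP$ be its open substack with truncation $P$. On $\dP\times X$ complete the universal pair to a triangle
\[q^*V\xrightarrow{\ s\ }F\xrightarrow{\ \pi\ }Q .\]
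An infinitesimal automorphism of the pair is an endomorphism $c$ of $F$ together with a null-homotopy of $cs$, that is, a factorization $c=b\pi$. Hence
\[\CA=\BT_\dP[-1]=\Homp(Q,F),\]
and the tangent map of $\dP\to\mathfrak M$ is $b\mapsto b\pi$. Since $Q[-1]=[V\to F]$, our hypothesis on $P$ says that $\dP$ is quasi-smooth. The virtual class it induces is $[P]^\vir$, because on a projective scheme the virtual class depends only on the $K$-theory class of the obstruction theory \cite{Si}. We use the notation of Section \ref{sec: parts} with $Y=\dP$.

We calculate with morphisms \emph{with coefficients in} $\CS$, that is, morphisms $G\to\CS\otimes G'$ with $G$ and $G'$ perfect. They are composed by multiplying coefficients, and the trace is cyclic because $\CS$ is commutative. An $\CO_\dP$-linear derivation of $\CS$ acts on the coefficients. This action satisfies the Leibniz rule, commutes with traces, and kills morphisms with constant coefficients, such as $\pi$. All these morphisms have degree zero, so no signs arise.

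The identity of $\CA$ is an element $a\in H^0(\dP,\CS^1\otimes\CA)$, which we view as a morphism $Q\to F$ with coefficients in $\CS^1$. Every vector field $v$ satisfies $v(a)=v$. Define
\[\Phi=a\pi,\qquad v_k=\Phi^ka\in H^0(\dP,\CS^{k+1}\otimes\CA)\qquad(k\geq0).\]
Then
\begin{equation}\label{eq: vPhi}
v_k(\Phi)=v_k(a)\,\pi=\Phi^{k+1}.
\end{equation}
For $f\colon Z\to P$, write $F_Z$ for the pullback of $F$ to $Z\times X$. When we apply $f^*$ to a morphism with coefficients, we also apply $f^*\CS\to\CS_Z$ to the coefficients. Then $f^*a$ is the tangent map of $Z\to\dP$. Consequently
\begin{equation}\label{eq: atiyah}
f^*\Phi\ \text{ is the Atiyah class of $F_Z$ along $Z$.}
\end{equation}

\subsection{The derivation term}
Let $\Psi\colon F\to q^*\Omega_X[1]\otimes F$ be the Atiyah class of $F$ along $X$. Regard $\Phi$ and $\Psi$ as having coefficients in $\CS\boxtimes\CS_X$, whose cohomology is $H^\bullet(\dP,\CS)\otimes H^\bullet(X)$. Define an algebra homomorphism
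\[\widetilde\xi\colon\BD\to H^\bullet(\dP,\CS),\qquad
\widetilde\xi\big(i!\,\ch_i(\gamma)\big)=\int_X\tr\big(\Phi^ie^\Psi\big)\,\gamma .\]
For $\gamma\in H^{r,s}(X)$, this element lies in $H^{s-r}(\dP,\CS^i)$.

\begin{lemma}\label{lem: R}
We have $v_k\circ\widetilde\xi=\widetilde\xi\circ\bR_k$, and $f^*\circ\widetilde\xi=\xi_{F_Z}$ for every $f\colon Z\to P$.
\end{lemma}

\begin{proof}
It suffices to check both identities on generators. The derivation $v_k$ kills $\Psi$, so \eqref{eq: vPhi} gives
\[v_k\tr(\Phi^ie^\Psi)=i\tr(\Phi^{i+k}e^\Psi).\]
This is the first identity.

By \eqref{eq: atiyah}, the Atiyah class of $F_Z$ is $f^*\Phi+f^*\Psi$. The summands commute by naturality of the Atiyah class along $X$. So $\ch(F_Z)=f^*\tr(e^\Phi e^\Psi)$. Only the terms of degree $m-r$ in $\Psi$ pair non-trivially with $\gamma\in H^{r,s}(X)$, and in $\ch_{i+m-r}(F_Z)$ these have degree $i$ in $\Phi$. Comparing with \eqref{eq: xi} gives the second identity.
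\end{proof}

\subsection{The divergence term}

\begin{lemma}\label{lem: cardy}
Let $G$ and $G'$ be perfect complexes on $Z\times X$, with Atiyah classes $\Phi_G$ and $\Phi_{G'}$ along $Z$. The trace of the endomorphism $b\mapsto\Phi_{G'}^j\,b\,\Phi_G^i$ of $\Homp(G,G')$ is the restriction of $(\xi_G\otimes\xi_{G'})(\bt_{ij})$ to the diagonal of $Z\times Z$.
\end{lemma}

\begin{proof}
Form $\Homp(G,G')$ on $Z\times Z$, taking $G$ from the first factor and $G'$ from the second. Atiyah classes along the base are compatible with duals, tensor products and $p_*$. So the Atiyah class of this complex is $b\mapsto\Phi_{G'}b-b\,\Phi_G$. Left and right composition commute, and their coefficients are one-forms on the second and first factor respectively. The component of the Chern character in $H^{i,\bullet}(Z)\otimes H^{j,\bullet}(Z)$ is therefore
\[\frac{(-1)^i}{i!\,j!}\tr\big(b\mapsto\Phi_{G'}^j\,b\,\Phi_G^i\big).\]
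Compare with the same component of \eqref{eq: grr}, and restrict to the diagonal.
\end{proof}

\begin{lemma}\label{lem: T}
For every $f\colon Z\to P$ we have $f^*(\dv v_k)=\xi_{F_Z}(\bT_k-\bp_k)$.
\end{lemma}

\begin{proof}
By the Leibniz rule, the Jacobian of $v_k=a\pi a\cdots\pi a$ is the endomorphism
\[b\longmapsto\sum_{i+j=k}(a\pi)^j\,b\,(\pi a)^i\]
of $\Homp(Q,F)$. For $i\geq1$, the $(i,j)$ term is the composite
\[\Homp(Q,F)\xrightarrow{\ b\,\mapsto\, b\pi\ }\Homp(F,F)\xrightarrow{\ c\,\mapsto\,\Phi^jc\,\Phi^{i-1}a\ }\Homp(Q,F).\]
By cyclicity, it has the same trace as $c\mapsto\Phi^jc\,\Phi^i$ on $\Homp(F,F)$. By \eqref{eq: atiyah} and Lemma \ref{lem: cardy}, this trace pulls back to the restriction of $(\xi_{F_Z}\otimes\xi_{F_Z})(\bt_{ij})$ to the diagonal.

For $i=0$, Lemma \ref{lem: cardy} applies directly and gives the restriction of $(\xi_{Q_Z}\otimes\xi_{F_Z})(\bt_{0k})$. Now $\ch(Q_Z)=\ch(F_Z)-q^*\ch(V)$, and
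\[\sum_t(-1)^{m-r_t}\Big(\int_X\ch(V)\gamma_t^L\Big)\gamma_t^R=\ch(V^\vee)\td(X).\]
So this term is the restriction of $(\xi_{F_Z}\otimes\xi_{F_Z})(\bt_{0k})$, minus $\xi_{F_Z}(\bp_k)$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: pairs}]
We may assume that the virtual dimension $d$ is non-negative. Write $[P]^\vir$ as in \eqref{eq: cycle}. By linearity we may take $D$ to be a product of symbols $\ch_i(\gamma)$ with each $\gamma$ of pure Hodge type. Then $x=\widetilde\xi(D)$ lies in $H^e(\dP,\CS^n)$, where $n$ is the sum of the indices $i$ and $2n+e$ is the degree of $D$. On each $Z_\nu$ the realization of $\bL_k^VD$ has Hodge type $(n+k,n+k+e)$. Its integral therefore vanishes unless $e=0$ and $n+k=d$.

In the remaining case $xv_k\in H^0(\dP,\CS^{d+1}\otimes\CA)$. By \eqref{eq: leibniz} and Lemmas \ref{lem: R} and \ref{lem: T},
\[f_\nu^*\dv(xv_k)=f_\nu^*\,\xi_F\big(\bR_kD+(\bT_k-\bp_k)D\big)=f_\nu^*\,\xi_F(\bL^V_kD).\]
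Theorem \ref{thm: div} now gives \eqref{eq: virP}.
\end{proof}

\section{From pairs to sheaves}\label{sec: sheaves}

\subsection{The Euler class}

\begin{lemma}\label{lem: euler}
Let $P$ be a moduli space of pairs on which $\Homp(q^*V,F)$ is a vector bundle and the universal section vanishes nowhere. Let $E$ be the quotient bundle. Then the pushforward of $c_{\mathrm{top}}(E)\cap[P]^\vir$ along the map $P\to\CM$ classifying $F$ is primary.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be the Chern roots of $E$. By Grothendieck--Riemann--Roch,
\[\xi_F(\bp_i)=x_1^i+\dots+x_n^i+\delta_{i,0}.\]
Let $\bc\in\BD$ be the polynomial in $\bp_1,\bp_2,\dots$ which expresses the $n$th elementary symmetric function in power sums, so that $\xi_F(\bc)=c_{\mathrm{top}}(E)$. For $k\geq0$ we have $\bR_k\bp_i=i\,\bp_{i+k}$, which is how $\sum_jx_j^{k+1}\partial/\partial x_j$ acts on power sums. That operator multiplies $x_1\cdots x_n$ by $\sum_jx_j^k$. Hence $\xi_F(\bR_k\bc)=\xi_F\big((\bp_k-\delta_{k,0})\bc\big)$, and so
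\[\xi_F\big(\bL_k^V(\bc D)\big)=c_{\mathrm{top}}(E)\,\xi_F(\bL_kD-\delta_{k,0}D).\]
By Theorem \ref{thm: pairs}, the integral of the left side over $[P]^\vir$ is zero.
\end{proof}

\begin{theorem}\label{thm: stable}
The constraints \eqref{eq: virM} hold for every moduli space $M$ of stable sheaves on a smooth projective variety.
\end{theorem}

\begin{proof}
Let $V=\CO_X(-N)$ with $N\gg0$, and let $P$ parametrize the non-zero maps $V\to F$ with $F\in M$. The forgetful map $\Pi\colon P\to M$ is an \'etale locally trivial $\BP^n$-bundle for some $n\geq0$. So $P$ is projective, and it satisfies the hypotheses of Lemma \ref{lem: euler}. The bundle $E$ is the relative tangent bundle of $\Pi$, and the two obstruction theories differ by $E$. Thus $[P]^\vir=\Pi^*[M]^\vir$ \cite{Man}, and
\[(n+1)\int_{[M]^\vir}\Linv(D)=\int_{[P]^\vir}c_{\mathrm{top}}(E)\,\xi_F(\Linv D).\]
The right side is zero, because primary classes annihilate $\Linv(D)$.
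\end{proof}

This proves Theorem \ref{thm: A} in the form \eqref{eq: virM} when there are no strictly semistable sheaves. One more identity is needed for the general case.

\subsection{The Lie bracket}

\begin{lemma}\label{lem: bracket}
Let $X$ be a curve or a surface with $h^{2,0}=0$. If $u\in H_\bullet(\CM_\alpha)$ and $u'\in H_\bullet(\CM_\beta)$ are primary, then so is $u_{(0)}u'$.
\end{lemma}

\begin{proof}
For a polynomial $h(x)=\sum_{k\geq-1} h_kx^{k+1}$ put $\bR_h=\sum h_k\bR_k$, and define $\bT_h$ and $\bL_h$ likewise. If $h(0)=0$, then $\langle u,\bL_hD\rangle=h'(0)\langle u,D\rangle$, and the same holds for $u'$.

Think of $i!\,\ch_i(\gamma)$ as the monomial $x^i$. Then $\bR_h$ acts as $h(x)\partial_x$, and $e^{z\bR_{-1}}$ acts as the substitution $x\mapsto x+z$. The element $\bT_h$ is obtained from the polynomial
\[\hat h(x,y)=\frac{h(x)-h(y)}{x-y}\]
by replacing $x^iy^j$ with the image of $\bt_{ij}$ in $\BD$.

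Let $\sigma$ exchange the factors of the superalgebra $\BD\otimes\BD$, and define a linear map
\[\theta\colon\BC[x,y]\to\BD\otimes\BD,\qquad\theta(x^iy^j)=\bt_{ij}+\sigma(\bt_{ji}).\]
Thus $x$ refers to the first factor and $y$ to the second. By \eqref{eq: grr}, the element $\theta((x-y)^n)$ realizes to $n!\,\ch_n(\Theta)$ on $\CM_\alpha\times\CM_\beta$. In particular $\theta(1)$ realizes to $\rho$. By Newton's identities,
\[\be=z^\rho\exp\theta\Big(\log\Big(1+\frac{x-y}{z}\Big)\Big)\in(\BD\otimes\BD)((z^{-1}))\]
realizes to $\sum_nz^{\rho-n}c_n(\Theta)$.

Let $\Sigma^*\colon\BD\to\BD\otimes\BD$ be the homomorphism sending each generator $D$ to $D\otimes1+1\otimes D$, and put $\Sigma_z=(e^{z\bR_{-1}}\otimes1)\Sigma^*$. Then \eqref{eq: product} reads
\begin{equation}\label{eq: dual}
\langle u_{(0)}u',D\rangle=(-1)^{\chi(\alpha,\beta)}\Res_zI_D(z),\qquad I_D(z)=\langle u\boxtimes u',\ \be\,\Sigma_zD\rangle .
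\end{equation}

Fix $k\geq0$, and put $h(x)=x^{k+1}$ and $g(x)=h(x+z)-h(z)$. Consider the derivation
\[\nabla=\bR_g\otimes1+1\otimes\bR_h+h(z)\partial_z .\]
In terms of the variables $x,y,z$, it sends $x+z$ to $h(x+z)$, $y$ to $h(y)$, and $z$ to $h(z)$. We have
\begin{align*}
\Sigma_z\bR_hD&=\nabla\Sigma_zD,\\
\Sigma_z\bT_h&=\bT_g\otimes1+1\otimes\bT_h+\theta\big(\hat h(x+z,y)\big),\\
\nabla\be&=\Big(\theta\big(\hat h(x+z,y)\big)+z^k\big(\rho-\theta(1)\big)\Big)\be .
\end{align*}
The first identity holds on generators by the chain rule. The second follows by expanding the quadratic element $\bT_h$, using that $\hat h$ is symmetric and that $\hat h(x+z,y+z)=\hat g(x,y)$. The third holds because $\nabla$ sends $\log(x+z-y)$ to $\hat h(x+z,y)$ and $\log z$ to $z^k$.

Multiples of $\rho-\theta(1)$ realize to zero. Modulo these, the three identities give
\[\be\,\Sigma_z\bL_hD\equiv\big(\bL_g\otimes1+1\otimes\bL_h+h(z)\partial_z\big)\big(\be\,\Sigma_zD\big).\]
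Pair this with $u\boxtimes u'$. Since $g(0)=h(0)=0$ and $g'(0)=h'(z)$, we find
\[I_{\bL_kD}=\big(h'(z)+h'(0)+h(z)\partial_z\big)I_D=\delta_{k,0}\,I_D+\partial_z\big(h(z)I_D\big).\]
A derivative has no residue, so the lemma follows from \eqref{eq: dual}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: A}}

\begin{theorem}\label{thm: final}
Let $X$ be a curve or a surface with $h^{2,0}=0$. Let $M_\alpha$ be a moduli space of slope or Gieseker semistable torsion-free sheaves on $X$, or of semistable one-dimensional sheaves on $X$. Then $[M_\alpha]^\inva$ has a primary representative. If there are no strictly semistable sheaves, then \eqref{eq: virM} holds.
\end{theorem}

\begin{proof}
We use induction on $r(\alpha)$ in the definition \eqref{eq: recursion}. The class $u_\alpha$ of \eqref{eq: u} is primary by Lemma \ref{lem: euler}. In a term with $l\geq2$, every $\alpha_i$ has smaller multiplicity than $\alpha$. By induction and Lemma \ref{lem: bracket}, each such term has a primary representative. Primary classes form a vector space, so the remaining term $\chi_\alpha[M_\alpha]^\inva$ has one too. As $\chi_\alpha\neq0$, the first assertion follows. The second is a case of Theorem \ref{thm: stable}.
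\end{proof}

\end{document}
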